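\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{teo}{Theorem}[section]
\newtheorem{pro}[teo]{Proposition}
\newtheorem{lem}[teo]{Lemma}
\newtheorem{defin}[teo]{Definition}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\def\a{\alpha}\def\s{\sigma}\def\k{\kappa}\def\e{\epsilon}\def\p{\partial}
\def\H{\mathcal H}\def\A{\mathcal A}\def\dd{\mathfrak d}\def\ls{\lesssim}
\def\Ai{\operatorname{Ai}}\def\curv{\operatorname{curv}}\def\ts{\tilde s}
\def\tt{\mathsf t}\def\xx{\mathsf x}\def\hh{\mathsf h}\def\TT{\mathsf T}
\newcommand{\av}[1]{\langle #1\rangle}

\title{Vanishing surface tension for the two-phase Euler equations\\ up to and beyond Moore's singularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study a periodic vortex sheet between two perfect fluids of equal density, with surface tension of size $\s$, issued from a fixed small analytic perturbation of the flat sheet. For $\s=0$ its curvature blows up at a finite time $T$, as Moore predicted. We determine the limit $\s\to0$ through this singularity. The solutions converge on the closed interval $[0,T]$ and stay analytic for a further time of order $\s^{2/3}$. In a space-time window of size $\s^{2/3}$ the curvature has size $\s^{-1/3}$, and after rescaling it converges to an explicit profile built from the Airy function. The first zero of the Airy function gives the time at which this regime ends.
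\end{abstract}

\section{Introduction}

\subsection{Description of the problem}
Two inviscid incompressible fluids of density one fill the parts of the plane above and below a $2\pi$-periodic curve $S_t$. The velocity $\mathbf v$ and the pressure $p$ satisfy
\begin{equation}\tag{E}\label{E}
\mathbf v_t+\mathbf v\cdot\nabla\mathbf v=-\nabla p,\quad \nabla\cdot\mathbf v=\nabla\times\mathbf v=0\quad\text{off }S_t,\qquad \mathbf v\to(\mp1,0)\ \text{ as }y\to\pm\infty,
\end{equation}
\begin{equation}\tag{BC}\label{BC}
S_t\text{ moves with the normal velocity of both fluids},\qquad p_{\rm above}-p_{\rm below}=2\s\curv .
\end{equation}
Here $\curv$ is the curvature of $S_t$. We fix the initial data and let $\s\to0$.

For $\s>0$ the problem is locally well posed \cite{Am,SZ}, but the time of existence given by these results shrinks with $\s$. Pusateri \cite{Pu} obtained estimates uniform in $\s$ when the density of one fluid tends to zero fast enough, and deduced convergence to the one-phase problem. Lannes \cite{La} weakened the required relation between the parameters by means of a nonlinear version of Kelvin's criterion. In both works the Kelvin--Helmholtz instability is suppressed. We are concerned with the opposite regime, in which it drives the motion.

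For $\s=0$ the problem is solvable for analytic data \cite{SSBF}. It is elliptic: $C^{1,\mu}$ sheets with a nonzero velocity jump are automatically smooth \cite{KL,Wu}. Moore \cite{Mo} predicted by formal asymptotics that a sinusoidal perturbation of size $\e$ develops a singularity of order $3/2$ at a time of order $\log(1/\e)$; see also \cite{Kr,CBT,ZK,MW}. Caflisch and Orellana \cite{CO1} proved existence for times of this order. Solutions with a singularity prescribed at the final time were constructed in \cite{DR,CO2}. The effect of a small surface tension on Moore's singularity has been examined numerically and formally \cite{HLS1,HLS2,Si,HFV}. We know of no published theorem that follows the limit $\s\to0$ to the singular time.

We prove such a theorem, and continue it past the singular time. Near the singularity the solution is described by the Airy function, on the scale $\s^{2/3}$. This is much larger than the capillary length $\s$.

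Section \ref{secform} puts the equations in a form suited to complex values of the parameter. The results are stated in section \ref{secthm}. In \ref{secprel} we collect preliminary estimates, and in \ref{secinv} we describe the singularity for $\s=0$. The limit is treated in \ref{secmain}. The appendix contains the proofs of two technical lemmas.

\subsection{The complex approach to the interface}\label{secform}

\subsubsection{Arclength formulation}
Following \cite{HLS1,Am}, parametrize $S_t$ by $z(t,\a)$, with $z-\a$ periodic and $z_\a=\ell(t)e^{i\theta}$. Put $\k=\theta_\a$, so that $\curv=\k/\ell$, and write the jump of the tangential velocity as $2\ell G$. Let $\av\cdot$ be the mean over a period, $P_\pm$ the projections on strictly positive and strictly negative frequencies, and $\H=i(P_--P_+)$. The average $W$ of the two velocities obeys
\[
\overline W=\frac{\ell^2}{2\pi i}\,{\rm pv}\!\!\int_0^{2\pi}\!G(\a')\cot\frac{z(\a)-z(\a')}2\,d\a',\qquad W=z_t+bz_\a,\qquad (\ell^2G)_t+(b\ell^2G)_\a=\frac{\s\k_\a}{\ell},
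\]
where $b$ is real and normalized by $\av b=0$. The condition at infinity reads $\av G=\ell^{-2}$. Computing $W_\a/z_\a$ from the first two relations gives
\begin{equation}\label{sys}
\begin{aligned}
\theta_t+b\k&=\H G_\a+K_1, & b_\a&=-\H(G\k)+K_2-\av{K_2},\\
G_t+bG_\a&=G\H(G\k)-G(K_2+\av{K_2})+\s\ell^{-3}\k_\a, &\dot\ell&=\av{K_2}\ell ,
\end{aligned}
\end{equation}
where $K_1,K_2$ are the real functions defined by
\begin{equation}\label{K}
K_2-iK_1=\frac1{2\pi i}\int_0^{2\pi}N(\a,\a')(G_\a-iG\k)(\a')\,d\a',\qquad
N=\frac{z_\a(\a)^2}{z_\a(\a')}\cot\frac{z(\a)-z(\a')}2-\cot\frac{\a-\a'}2 .
\end{equation}
The kernel $N$ has no pole on the diagonal. The pair $(\k,G_\a)$ determines the state up to translation, since $z_\a=e^{i\theta}/\av{e^{i\theta}}$.

\subsubsection{The unstable and stable unknowns}
Write $f^*(\a)=\overline{f(\bar\a)}$. We call a function \emph{negative} if it is periodic, holomorphic, and tends to $0$ as $\Im\a\to-\infty$. Define
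\[
u=P_-(G\k+G_\a),\qquad v=P_-(G\k-G_\a),\qquad k_0=\av{G\k},\qquad c=b-iG,
\]
and let $U,V$ be the negative primitives of $u,v$. On the real axis,
\begin{equation}\label{curv}
\curv=\frac{\Re u+\Re v+k_0}{\ell G}.
\end{equation}
Small $(u,v)$ determine the state (Lemma \ref{lemrem}). If $B$ is the primitive of $K_2-\av{K_2}$ with mean zero, then
\begin{equation}\label{speeds}
c=e_1-iU,\quad c^*=e_2-iV,\qquad e_1=iV^*+B-i\ell^{-2},\quad e_2=iU^*+B+i\ell^{-2}.
\end{equation}
We compute the equations for $G\k$ and $G_\a$ from \eqref{sys}, and use $P_-(f\H f)=i(P_-f)^2+i\av fP_-f$. This shows that \eqref{sys} is equivalent to
\begin{equation}\label{proj}
u_t+\p P_-(cu)=iuv+\mathcal F_1+S_1,\qquad v_t+\p P_-(c^*v)=iuv+\mathcal F_2+S_2 .
\end{equation}
Here $\p=\p_\a$ and, with $\tilde K=K_2+\av{K_2}$,
\begin{gather*}
S_{1,2}=\s\ell^{-3}P_-(\k\k_\a\pm\k_{\a\a}),\qquad \mathcal R=P_-\big[G\p K_1-G\k\tilde K+k_0(iG\k-b_\a)\big],\\
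\mathcal F_1=\mathcal R-\p P_-(c^*u^*+G\tilde K),\qquad \mathcal F_2=\mathcal R-\p P_-(cv^*-G\tilde K).
\end{gather*}

The functions $u,v$ will be holomorphic in a region containing the lower half-plane, but $e_1,e_2$ will not. We therefore redefine $e_j(\a)=e_j(\Re\a)$ for $\Im\a<0$, and set $c_1=e_1-iU$, $c_2=e_2-iV$. Then \eqref{proj} holds pointwise in the form
\begin{equation}\label{uv}
u_t+c_1u_\a=iu^2+iuv+F_1+S_1,\qquad v_t+c_2v_\a=iv^2+iuv+F_2+S_2,
\end{equation}
where $F_1=\mathcal F_1+e_1u_\a-\p P_-(e_1u)$ and $F_2=\mathcal F_2+e_2v_\a-\p P_-(e_2v)$.

\subsubsection{The mechanism}
Since $c_1\approx-i$, the unknown $u$ is carried towards the real axis from above. This is the Kelvin--Helmholtz instability. The unknown $v$ is carried upwards and stays small. What remains of \eqref{uv} is
\[
U_t-i(1+U)U_\a\approx\tfrac\s2U_{\a\a}.
\]
For $\s=0$ this is the complex Burgers equation behind Moore's prediction \cite{Mo,CO1,ZK}. It creates a square-root branch point, which travels to the real axis. Surface tension acts on this branch point as a \emph{viscosity}. In the viscous Burgers equation a branch point is replaced by poles located at the zeros of an Airy function; see \cite{CHKO}. We show that the full system behaves in the same way.

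\section{Theorems on the singular limit}\label{secthm}

\begin{defin}
Initial data $(\theta_0,G_0)$ are $(M,\e)$-admissible if they extend holomorphically to $|\Im\a|<\log\frac1{M\e}$, satisfy $|\theta_0|+|G_0-1|\le1$ there, and $|\av{(\theta_0+G_0)e^{i\a}}|=\e$.
\end{defin}

We first need a precise description of the solution without surface tension.

\begin{pro}\label{proinv}
For each $M$ there is $\e_0>0$ such that the following holds for $(M,\e)$-admissible data with $\e\le\e_0$. The solution with $\s=0$ is analytic on $[0,T)$, where
\[
T+1+\log T=\log(1/\e)+O(T^{-1/2}).
\]
There are constants $\ell_*,G_*=1+O(T^{-1})$ real and $\delta=T^{-1}(1+O(T^{-1/2}))$ complex, and a real function $\a_0\in C([0,T])$, such that for $\tau=T-t>0$ and $|x|\le\pi$
\begin{equation}\label{moore}
\curv(t,\a_0(t)+x)=\frac1{\ell_*G_*}\Im\frac{\delta}{\sqrt{2(G_*\tau+ix)}}+O\big((\tau+|x|)^{-3/8}\big).
\end{equation}
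\end{pro}

Let $\A=\Ai'/\Ai$, and let $-\mathfrak a=-2.338\ldots$ be the first zero of $\Ai$. With the principal cube root, define
\[
\Lambda=(2\delta^2\ell_*^6G_*^2)^{1/3},\qquad \tt_*=\frac{\mathfrak a\Re\Lambda^{-1}}{G_*},\qquad
\mathcal P(\tt,\xx)=-\frac{\Im\big[\Lambda^2\A'\big(\Lambda(i\xx-G_*\tt)\big)\big]}{\ell_*^4G_*^2}.
\]

\begin{teo}[\bf The limit through the singularity]\label{teo}
For each $M$ there is $\e_0>0$ with the following property. Fix $(M,\e)$-admissible data with $\e\le\e_0$, and fix $\tt_1\in(0,\tt_*)$.
\begin{enumerate}
\item For all small $\s>0$, the solution of \eqref{E}-\eqref{BC} with these data exists and is analytic on $[0,T+\tt_1\s^{2/3}]$.
\item As $\s\to0$, $(\theta^\s,G^\s)\to(\theta^0,G^0)$ in $C([0,T];C^\mu)$ for every $\mu<1/2$.
\item There are real functions $\a_\s(t)$, with $\a_\s(T)\to\a_0(T)$, such that
\[
\sup_{|\xx|\le\pi\s^{-2/3}}\Big|\s^{1/3}\curv^\s\big(t,\a_\s(t)+\s^{2/3}\xx\big)-\mathcal P(\tt,\xx)\Big|\longrightarrow0,\qquad t=T+\s^{2/3}\tt,
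\]
uniformly for $\tt$ in compact subsets of $(-\infty,\tt_1]$.
\end{enumerate}
\end{teo}

We add some comments before the proofs.
\begin{enumerate}
\item \emph{Size of the curvature.} At the singular time, $\max|\curv^\s|\sim\s^{-1/3}\max|\mathcal P(0,\cdot)|$.

\item \emph{The time $\tt_*$ is sharp.} The function $\A'$ has a double pole at $-\mathfrak a$. Hence $\max|\mathcal P(\tt,\cdot)|$ grows like $(\tt_*-\tt)^{-2}$, and no bound $C\s^{-1/3}$ on the curvature holds up to the time $T+\tt_*\s^{2/3}$. To leading order in $T$, the delay is
\[
\tt_*\s^{2/3}\approx2.338\,(T^2\s^2/2)^{1/3}.
\]

\item \emph{Universality.} The data enter $\mathcal P$ only through $\delta,\ell_*,G_*$, which are determined by the solution with $\s=0$. Since $\A(z)\sim-\sqrt z$, the profile matches \eqref{moore} as $\tt\to-\infty$.

\item \emph{Moore's data.} The sheet $\Gamma+i\e'\sin\Gamma$, with uniform circulation in $\Gamma$, is admissible with $\e\sim\e'/2$. In Moore's unit of time, $t_c=2T$, the formula for $T$ becomes his relation $1+t_c/2+\log t_c\approx\log(4/\e')$.

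\item \emph{What is not proved.} We do not describe the motion after $T+\tt_*\s^{2/3}$. We do not treat unequal densities or vorticity in the bulk.
\end{enumerate}

\section{Proofs of the statements}

We use small absolute constants $q$, $\beta=10^{-4}$ and $\eta\ll\beta$. Then $\e_0$ is chosen small, so that $T$ is large, and finally $\s$ is taken small. Constants in $\ls$ may depend on $M,q,\eta$, but not on $T$ or $\s$. Constants $C$ may also depend on the data and on $\tt_1$. In an exponent, $O(\eta)$ is an absolute multiple of $\eta$. In periodic weights, $|x|$ and $|w|$ denote the distance to $2\pi\mathbb Z$. Negative functions decay exponentially with depth, so it is enough to estimate them within distance $1$ of the boundary.

\subsection{Preliminary estimates}\label{secprel}

Write $\a=x+iy$. Given $r>0$ and $x_0\in\mathbb R$, we use two kinds of domain, each with a weight:
\begin{itemize}
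\item[(W)] $\Omega=\{y<H(x)\}$, where $H=r+q^2|\sin\frac{x-x_0}2|$, and $\dd=\min(1,H(x)-y)$;
\item[(H)] $\Omega=\{y\le r\}$ and $\dd\approx\min(1,|\a-x_0-ir|+\lambda)$, for some $0<\lambda\ls r$.
\end{itemize}
In both cases put
\[
\Sigma=\Omega\cap\{y\ge0\},\quad \varrho=\min(1,r),\quad \rho=\min(1,r+|x-x_0|),\quad \omega_a=\varrho^{-a}\log^2(2/\varrho)\,e^{-r}.
\]
If $\dot r\le-1/2$ and $a<1$, then $\int\omega_a\,dt$ is bounded by a constant depending only on $a$.

\begin{lem}[\bf Remainders]\label{lemrem}
\emph{(i)} Let $0\le a<1$. If $F$ is periodic and holomorphic, and $|F|\le\dd^{-a}$ on $\Omega\cap\{y\ge r/4\}$, then $|P_-F|\ls\log(2/\varrho)\dd^{-a}$ on $\Omega$.

\emph{(ii)} Let $\frac12\le a<1$, and let $u,v$ be negative with $A=\sup_\Omega\dd^a(|u|+|v|)\le A_0(a)$. Then $(u,v)$ determines a state, and on $\Sigma$
\begin{gather*}
|\k|+|G_\a|\ls A\dd^{-a},\qquad |\theta|+|G-1|+|b|+|e_1+i|+|e_2-i|\ls A,\qquad |\ell-1|+|k_0|\ls A^2,\\
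|K_j|\ls A^2e^{-r}\rho^{1-2a}\log(2/\rho),\qquad |\nabla e_j|\ls A\omega_a .
\end{gather*}
On $\Omega$ we have $|F_j|\ls A^2\omega_a\dd^{-a}$.

\emph{(iii)} For two such pairs, the differences of these quantities satisfy the same bounds, with one factor $A$ replaced by the norm of the difference of the pairs.

The constants depend on $a$.
\end{lem}

Next we describe the solution of the inviscid Burgers equation with one harmonic. Let $\zeta(s,w)$ be the negative solution of
\[
\zeta=e^{-iw}e^{(1-s)(\zeta-1)},\qquad\text{and put}\qquad j=1-(1-s)\zeta .
\]
Then $\zeta_w=-i\zeta/j$ and $\zeta_s=\zeta(1-\zeta)/j$. With $\tau=T-t$, the function $\delta(\zeta(\delta\tau,w)-1)$ solves $U_t-iUU_w=0$ for every $\delta$. For $w=x+iy$ define
\[
\Omega_s=\{y<qs^2+q^2|\sin\tfrac x2|\},\qquad h=\min(1,qs^2+q^2|\sin\tfrac x2|-y),\qquad d=\min(1,|w|+s^2),
\]
so that $h\ls d$.

\begin{lem}[\bf The inviscid profile]\label{lemlam}
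Let $0<s\le1$ and $s'\in\mathbb C$, with $|s'-s|\le qs$. Then $\zeta(s',\cdot)$ is negative on $\Omega_s$, and
\[
|j|\approx\sqrt d,\qquad |\zeta-1|\ls\sqrt d,\qquad |\zeta_s|\ls1,\qquad 1-\zeta=\sqrt{s'^2+2iw}-s'+O(d)\quad(|w|\le1).
\]
For $s'=s$ we have $|\zeta/j|\le1.05/s$. Moreover, if $q/4\le q'\le q$ and $y\le q's^2+q^2|\sin\frac x2|$, then
\begin{equation}\label{outflow}
2q's+\Re(1-\zeta)-q^2|\zeta-1|\gtrsim\sqrt d .
\end{equation}
\end{lem}

Inequality \eqref{outflow} says that characteristics, followed backwards in time, move away from the boundary of $\Omega_s$. Both lemmas are proved in the appendix.

Now let $\s>0$. We write $\|\cdot\|_k$ for the $H^k$ norm on the line $\Im\a=r(t)$, and $w_k=\|(u,v)\|_k$. For a real function, the positive frequencies on this line are dominated by the negative ones.

For fixed $\s$, a state which is small as in Lemma \ref{lemrem}, with $G_\a$ and $|D|^{1/2}\k$ in $H^m$ on the lines $|\Im\a|=r_0$, generates a solution in $|\Im\a|<r_0-t/4$. Its time of existence depends only on $\s$, $r_0$ and these norms. This follows by Fourier truncation from the energy $\s\ell^{-3}\||D|^{1/2}\k\|_m^2+\|G_\a\|_m^2$. Indeed, the dispersive terms cancel, and the shrinking of the strip produces the damping $|D|/4$. This damping absorbs the terms $b\p$, since $b$ is small, and the other terms, which lose at most half a derivative. The solution is unique by \cite{Am}. Our strips will shrink faster, so the computations below are legitimate, and a bound on these norms implies continuation.

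\begin{lem}[\bf High derivatives]\label{lemhigh}
Consider a solution satisfying the hypothesis of Lemma \ref{lemrem}(ii) in $\Im\a\le r(t)$, for $t\in[t_0,t_1]\subset[0,T+1]$, with $\dot r\le-1/2$. Let $n(t)$ be nondecreasing, with $1/\varrho\le n\le\s^{-3/4}$ and $|u|+|v|\le\s^\eta n^{1/2}$. Assume that on the line $\Im\a=r$ either
\[
\Im c-\dot r\ge n^{-1/2},\qquad\text{or}\qquad \Im c-\dot r\ge-\s n\ \text{ and }\ \s n\ge n^{-1/2}.
\]
Then, for every integer $m\ge2$ and small $\s$,
\[
E=\|\p^mu\|_0^2+\|\p^mv\|_0^2+2\s\ell^{-3}\||D|^{1/2}\p^mP_-\k\|_0^2\quad\text{satisfies}\quad E(t)\le E(t_0)+C_mn^{2m+5}.
\]
\end{lem}

\begin{proof}
Put $M_0=\s^\eta n^{1/2}$. On the top line, $K_2-iK_1=z_\a^2\Phi(z(\a))-\Psi(\a)$, where $\Phi,\Psi$ are Cauchy integrals over the real axis. Their derivatives of order $l$ are $O(M_0\varrho^{-l}\log(2/\varrho))$. The terms $P_-(c^*u^*)$ and $P_-(cv^*)$ have the same structure. Moser's inequalities and interpolation therefore give
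\[
\|\k\|_k+\|c_\a\|_k\le C(w_k+n^{k+2}),\qquad \|K_j\|_{k+1}+\|\mathcal F_j\|_k\le Cn^{1/2}(w_k+n^{k+2}).
\]
Also $|c_\a|+|\H c_\a|\le Cn^{1/2}$ on that line.

On the moving line, $\p_t+c\p$ becomes $\frac d{dt}+(c-i\dot r)\p$, and $\p=-i|D|$ on negative functions. Suppose $\Im c-\dot r\ge\mu$. The pointwise inequality $\Re(\bar f|D|f)\ge\frac12|D||f|^2$ of \cite{CC} yields
\[
\Re\int\bar f\,(c-i\dot r)\p f\,dx\ge\mu\||D|^{1/2}f\|_0^2-Cn^{1/2}\|f\|_0^2
\]
for negative $f$. The same holds for $c^*$, with $\mu=1$.

The terms $\pm\k_{\a\a}$ in \eqref{proj} contribute $4\s\ell^{-3}\Re\int\overline{\p^mP_-G_\a}\,\p^{m+2}P_-\k$ to $\dot E$. Since $\k_t=|D|G_\a-\p(b\k)+\p K_1$, this cancels exactly against the contribution of $|D|G_\a$ to the last term of $E$. That last term also produces $4\s\ell^{-3}\dot r\|\p^{m+1}P_-\k\|_0^2$, which absorbs the highest derivatives in $\p(b\k)$ and $\k\k_\a$. Hence
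\[
\dot E+2\mu\||D|^{1/2}\p^mu\|_0^2+\mathcal D\le Cn^{1/2}(w_m^2+n^{2m+4}),\qquad \mathcal D=\||D|^{1/2}\p^mv\|_0^2+\s\|\p^{m+1}P_-\k\|_0^2 .
\]
By interpolation with $w_0\le Cn^{1/2}$, the right side is at most $o(1)n^{-1/2}w_{m+1/2}^2+Cn^{2m+5}$, where $o(1)$ is as small as we wish. This settles the first case. In the second case, use $u=2P_-(G\k)-v$, interpolation for $\k$, and the smallness of $\s n$. They give $\s n\,w_{m+1/2}^2\le o(1)\mathcal D+Cn^{2m+4}$, and we conclude in the same way.
\end{proof}

We fix $m\ge20/\eta$ and use the lemma in the following form. Let $f$ be $u,v,\k$, a product or projection of these, or its difference with one of the comparison functions introduced below. Then $|\p^{m-1}f|\le Cn^{m+4}$. Let $I$ be a horizontal segment through $\a$, of length $\lambda_0=\s^\eta/n$. The Landau--Kolmogorov inequality gives
\begin{equation}\label{LK}
|\p^lf(\a)|\le C\lambda_0^{-l}\sup_I|f|+\s^5,\qquad l\le3 .
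\end{equation}

\subsection{Proof of Proposition \ref{proinv}}\label{secinv}

In this section $\s=0$ and $\|f\|_a=\sup_{\Omega_s}h^a|f|$. Such weights are classical in Cauchy--Kovalevskaya theory \cite{Wa}. We remove the unstable directions by adjusting parameters, as in the theory of shock formation \cite{BSV}.

\subsubsection{The linearized problem}
For negative $\psi$ and $f$ on $\Omega_s$, $0<s\le1$, consider
\begin{equation}\label{lin}
-\psi_s-i\p_w^2\big((\zeta-1)\phi\big)=f,\qquad \phi=\int_0^w\psi ,
\end{equation}
with data at $s=1$.

\begin{lem}\label{lemlin}
Suppose that $|f|\le A(s)h^{-1/2}+N\sqrt d\,h^{-11/8}$, where $\sup_s\int_s^1A(s')(s'-s)^{-1/4}ds'\le N$. Let
\[
\phi(1,w)=\pi_1(e^{-iw}-1)+\pi_2(e^{-2iw}-1)+\phi_1(w),\qquad \phi_1(0)=0,\quad\|\phi_1'\|_{3/8}\le N .
\]
There are $\pi_1,\pi_2=O(N)$, linear in $(f,\phi_1)$, for which $\|\psi(s)\|_{3/8}\ls N$ for all $s$.
\end{lem}

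\begin{proof}
The characteristics are $w=\xi-i(1-s)(e^{-i\xi}-1)$. Along them $\zeta=e^{-i\xi}$ and $w_\xi=j$. With $F=\int_0^wf$, the function $g(s,\xi)=j\phi$ is given by
\[
g(s,\xi)=\phi(1,\xi)+\int_s^1jF\,ds',\qquad\text{and}\qquad \psi=j^{-2}g_\xi-j^{-3}j_\xi g .
\]
Integrating $f$ downwards, across and upwards gives $|F|\ls A\sqrt d+N\sqrt d\,h^{-3/8}$.

The disc $|\xi|\le c_qs'$ corresponds to points where $h\approx d\approx s'^2$. There $|jF|\ls s'^{9/4}M(s')$, with $M=As'^{-1/4}+N/s'$. By Cauchy's estimates, the integrals $\int_0^1\p_\xi^k(jF)(s',0)ds'$ converge for $k=1,2$ and are $O(N)$. We choose $\pi_1,\pi_2$ so that $\p_\xi^kg(s,0)\to0$ as $s\to0$, for $k=1,2$. This is an invertible linear system. Note that $g(s,0)=0$.

Fix $(s,w)$, and let $J=\sqrt d$, so that $|\xi|\ls J$. Put $s_2=\min(1,C_qJ)$, with $C_q$ large. If $s_2<1$, then for $k=1,2$ and $|\xi'|\le c_qs_2/2$,
\[
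|\p_\xi^kg(s_2,0)|\ls\int_0^{s_2}s'^{9/4-k}M\ls Ns_2^{9/4-k},\qquad
|\p_\xi^3g(s_2,\xi')|\ls N+\int_{s_2}^1s'^{-3/4}M\ls Ns_2^{-3/4}.
\]
Thus $|g|+J|g_\xi|\ls NJ^{9/4}$ at time $s_2$. If $s_2=1$, we use the data instead.

For $s\le s'\le s_2$ we have $|j|\approx J$. By \eqref{outflow}, the depth increases at a rate $\gtrsim\sqrt d$ along the characteristic. In particular $h(s')\gtrsim h(s)+(s'-s)^2$. It follows that
\[
\int_s^{s_2}|F|\,ds'\ls NJ^{5/4},\qquad \int_s^{s_2}|f|\,ds'\ls Nh(s)^{-3/8}.
\]
Since $(jF)_\xi=j_\xi F+j^2f$, we obtain $|\psi|\ls N(J^{-3/4}+h^{-3/8})\ls Nh^{-3/8}$.
\end{proof}

\subsubsection{The fixed point}
For admissible data,
\[
U(0,\a)=\hat Ue^{-i\a}+O(\e^2e^{2y}),\qquad |\hat U|=\e(1+O(\e)),\qquad |v(0,\a)|\ls\e e^y,
\]
when $y\le\log\frac1{M\e}-2$. We use the variables $s=\tau/T$ and $w=\a-\gamma(t)$, where $\dot\gamma=c_1(t,\gamma)$. We seek $T$ and $\gamma$ with $\Im\gamma(T)=0$, and a solution of the form
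\[
u=\p_wU^L+\psi\ \text{ on }\Omega_s,\qquad U^L=\delta(\zeta(\delta\tau,w)-1),\qquad \delta=\frac{1+p_2}T,\qquad \hat Ue^{-i\gamma(0)}=\frac{1+p_1}T .
\]
Put $U^\flat=T^{-1}(\zeta(s,w)-1)$ and $\tilde e=e_1-e_1(\gamma)$. The first equation in \eqref{uv} becomes \eqref{lin}, with
\begin{equation}\label{f}
f/T=i\p_w^2\big[(U^L-U^\flat)\phi+\tfrac12\phi^2\big]-\tilde e\,u_w+iuv+F_1 .
\end{equation}
Expanding $\zeta(1+p_2,w)$ in $p_2$ shows that the initial condition has the form required in Lemma \ref{lemlin}, with
\begin{equation}\label{pi}
T\pi_1=p_1-2p_2,\qquad T\pi_2=p_2,\qquad \|\phi_1'\|_{3/8}\ls T^{-2}+T^{-1}|p_2|^2 .
\end{equation}
The second equation in \eqref{uv} becomes
\[
v_t+2iv_w=f_2:=F_2+iv^2+iuv-(c_2-\dot\gamma-2i)v_w .
\]
Both $f$ and $f_2$ are negative functions.

Let $T_0+1+\log T_0=\log(1/\e)$ and $\omega_0=\tau^{-3/5}e^{-\tau/5}$. The unknowns are $T,p_1,p_2$, and the functions $Y(s)=\Im\gamma/T$, $\psi(s,w)$, $v(s,w)$. They range over the convex set on which $\psi,v$ are continuous and negative, and
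\begin{gather}
|T-T_0|\le1,\qquad |p_j|\le T_0^{-1/2},\qquad Y(0)=0,\qquad|Y'-1|\le\tfrac12,\qquad \|\psi\|_{3/8}\le T^{-3/2},\notag\\
\|v\|_{3/8}\le C_1(T^{-1}e^{-t/2}+T^{-2}),\qquad \|v_w\|_{1/2}\le C_1(T^{-1}e^{-t/2}+T^{-2}\omega_0).\label{ball}
\end{gather}
In these bounds $T,t,\tau$ are evaluated at $T=T_0$, which changes them only by bounded factors. The sources do not depend on $\Re\gamma(t)$, by translation invariance.

Apply Lemma \ref{lemrem} in case (W), with $a=1/2$ and $r=TY+qs^2\ge\tau/2$. Allowing constants to depend on $C_1$, it gives $|F_j|\ls T^{-2}\omega_0h^{-1/2}$. Since $\p e_1=iv^*+K_2-\av{K_2}$, it also gives
\begin{equation}\label{e}
|\nabla e_1|\ls T^{-2}e^{-r/2}\rho^{-3/8},\qquad \dot\gamma=-i(1+T^{-1})+O(T^{-3/2}).
\end{equation}

We now define a map on this set.

\emph{The new $v$.} Set $v(t,w)=v(0,w-2it)+\int_0^tf_2(t',w-2i(t-t'))dt'$. For $T$ large, $\|f_2\|_{1/2}\ls T^{-2}\omega_0+T^{-3/2}e^{-t/2}$, with a constant independent of $C_1$. The depth increases by at least $2(t-t')$ under the integral. Cauchy's estimate and the exponential decay then reproduce \eqref{ball}, if $C_1$ is large.

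\emph{The new $\psi,p_1,p_2$.} We have $|\phi|\ls T^{-3/2}d^{5/8}$ and $|U^L-U^\flat|\ls T^{-3/2}\sqrt d$. Hence the first term in \eqref{f}, and $\tilde e\psi_w$, are $O(T^{-3}\sqrt d\,h^{-11/8})$. The other terms are $O(T^{-2}(\omega_0+e^{-t/2})h^{-1/2})$. For $\tilde e\,U^L_{ww}$ this uses $|\tilde e|\ls T^{-2}\omega_0d$ and $|U^L_{ww}|\ls T^{-1}d^{-3/2}$. So Lemma \ref{lemlin} applies with $N\ls T^{-7/4}$. It gives a new $\psi$ of size $T^{-7/4}$ and, through \eqref{pi}, new $p_j$ of size $T^{-3/4}$.

\emph{The new $Y$ and $T$.} Set $Y'=-\Im\dot\gamma$. By \eqref{e}, $TY(1)=T+1+\mathsf r$ with $\mathsf r=O(T^{-1/2})$. The new $T$ is the solution of
\[
T+1+\log T=\log(|1+p_1|/|\hat U|)-\mathsf r .
\]

The map sends the set into itself. It is continuous for locally uniform convergence, by dominated convergence. Its image is relatively compact, because the new functions are holomorphic in $w$ and locally Lipschitz in $s$. The Schauder--Tychonoff theorem gives a fixed point. At the fixed point the last equation says that $\Im\gamma(0)=TY(1)$, so we have solved \eqref{uv} with the given data. The analytic solution is unique \cite{SSBF}.

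\subsubsection{Behavior near the singularity}
Put $\a_0=\Re\gamma$. By \eqref{sys}, $\frac d{dt}G(t,\a_0(t))$ and $\dot\ell$ are $O(\tau^{-1/2})$. So $G(t,\a_0(t))$ and $\ell$ have limits $G_*$ and $\ell_*$. Since $\Im c=-G$ on the real axis,
\begin{equation}\label{gamma}
\Im\gamma=G_*\tau+O(\tau^{3/2}).
\end{equation}
On the real axis $h\approx d\approx\min(1,\tau+|x|)$. There $u=-i\delta\zeta/j+O(d^{-3/8})$ and $v=O(d^{-3/8})$. Lemma \ref{lemlam} and \eqref{curv} now give \eqref{moore}. \hfill$\blacksquare$

\medskip
We record that, for $|w|\le1$,
\begin{equation}\label{UI}
c_1-\dot\gamma=-iU^I+O(d^{5/8}),\qquad U^I:=\delta\big(\delta\tau-\sqrt{\delta^2\tau^2+2iw}\big).
\end{equation}
The same expansion holds for $-i(U-U(\gamma))$.

\subsection{Proof of Theorem \ref{teo}}\label{secmain}

A superscript $0$ refers to the solution just constructed. Set
\[
s_1=\s^{1/3-\beta},\qquad \ts=s+s_1 .
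\]
We first compare the two solutions at distance $\gtrsim s_1^2$ from the singularity, and then treat the inner region.

\subsubsection{The outer region}
Here $a=1-\eta$. We work in the half-plane
\[
\Im w\le y_1:=\tfrac q2s^2-s_1^2,\qquad 0\le t\le t_3,\qquad\text{where }\Im\gamma(t_3)=2s_1^2 .
\]
There $h\approx d\gtrsim\ts^2$, and $r=\Im\gamma+y_1\gtrsim\ts^2$. So we are in case (H), with $\dd=d$. Put $\tilde c^0=c_1^0-\dot\gamma$ and $\bar\omega=\omega_a+\omega_0+e^{-t/2}$, so that $\int\bar\omega\,dt\ls1$. Section \ref{secinv} and \eqref{outflow} give
\begin{equation}\label{zero}
\begin{gathered}
|\p^lu^0|+|\p^lv^0|\ls_lT^{-1}d^{-1/2-l},\qquad |u^0|\le1.1/\tau,\qquad |v^0|+\sqrt d\,|v^0_w|\ls T^{-1}\bar\omega,\\
|\tilde c^0|\ls T^{-1}\sqrt d,\qquad \Im\tilde c^0-\dot y_1\gtrsim T^{-1}\sqrt d .
\end{gathered}
\end{equation}

We evaluate the solution with surface tension at the time $\TT(t)$ and the point $\chi(t)+\gamma(t)+w$. The real functions $\TT,\chi$ vanish at $t=0$, and are defined by requiring
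\[
\tilde c:=\dot\TT c_1-\dot\chi-\dot\gamma=\tilde c^0\qquad\text{at }w=w_1:=-is_1^2 .
\]
Let
\[
\psi_1=u-u^0,\qquad\psi_2=v-v^0,\qquad\phi=\int_{w_1}^w\psi_1,\qquad Y_j=\sup d^a|\psi_j|,\qquad Y=Y_1+Y_2 .
\]

\begin{lem}\label{lemout}
The solution exists up to the time $\TT(t_3)$, and $Y\le C\s^{1-2\eta}\ts^{-2}$. Moreover $|\dot\TT-1|+|\dot\chi|\ls Y$, and $|\psi_2|\le\s^\beta$ as long as $s\ge s_1$.
\end{lem}

\begin{proof}
We assume $Y\le\s^{1-\beta}\ts^{-2}$ and improve this bound. It implies $|\psi_j|\ls\s^{2\beta}d^{-1/2}$. By Lemma \ref{lemrem}(iii), $|\dot\TT-1|+|\dot\chi|\ls Y$, and
\[
\tilde c-\tilde c^0=-i\phi+O(\omega_aYd+T^{-1}Y\sqrt d).
\]
In particular $\tilde c$ satisfies the second line of \eqref{zero}.

Lemma \ref{lemhigh} applies, in its first case, with $n=\s^{-3\eta}\ts^{-2}$. Apply \eqref{LK} to $\k-\k^0=O(Yd^{-a})$, and use $|\p^l\k^0|\ls d^{-1/2-l}$ and Lemma \ref{lemrem}(i). This gives
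\[
|S_j|\le\s^{1-2\eta}\ts^{-3}d^{-a}.
\]

Subtracting the equations \eqref{uv}, we find
\begin{align}
\p_t\psi_1+\tilde c\,\p_w\psi_1&=2iu^0\psi_1+iu^0_w\phi+O(\mathsf Ad^{-a}),\label{psi1}\\
\mathsf A&=\s^{1-2\eta}\ts^{-3}+\frac{Y_2}{T\ts}+\Big(\frac{\bar\omega}T+\frac{\ts^{-2\eta}}{T^2}+\frac{\s^\beta}{\ts}\Big)Y .\notag
\end{align}
The first two terms of $\mathsf A$ come from $S_1$ and $u\psi_2$. The term with $\bar\omega$ comes from $\psi_1v^0$ and the differences of $F_1$ and $e_1$. The last two come from the factor $\dot\TT-1$ and from $\psi_1^2$.

Integrate \eqref{psi1} from $w_1$ to $w$, and integrate $\tilde c\,\p_w\psi_1$ by parts. Since $|\tilde c^0(w_1)|\ls s_1^2/(T\ts)$,
\begin{equation}\label{phi1}
\phi_t+\tilde c\,\phi_w=iu^0\phi+O\big((\mathsf A+\mathsf BY)d^{1-a}\big),\qquad \mathsf B=\frac{s_1^2}{T\ts^3},\quad\int\mathsf B\,dt\ls1 .
\end{equation}

Follow a characteristic of $\tilde c$ backwards from $(t,w)$, and let primes denote values at an earlier time $t'$. The characteristic stays in the half-plane, and $\sqrt{d'}\approx\sqrt d+s'-s$. Hence $Q=d'/d$ satisfies $1\ls Q\ls(\ts'/\ts)^2$. Use $|u^0|\ls T^{-1}d^{-1/2}$ while $s'\le s+\sqrt d$, and $|u^0|\le1.1/\tau$ afterwards. This gives $\exp\int_{t'}^t|u^0|\ls Q^{0.55}$. With $Y_0=\sup d^{a-1}|\phi|$, equations \eqref{phi1} and \eqref{psi1} yield
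\[
Y_0(t)\ls\int_0^t\Big(\frac{\ts'}{\ts}\Big)^{1.2}(\mathsf A+\mathsf BY)\,dt',\qquad
Y_1(t)\ls\int_0^t\Big(\frac{\ts'}{\ts}\Big)^{1.2}\Big(\mathsf A+\frac{Y_0}{T\ts'}\Big)dt' .
\]

The function $\psi_2$ is transported with speed $2i+O(T^{-1})$. Its source is bounded by
\[
\big[\s^{1-2\eta}\ts^{-3}+T^{-1}(\bar\omega+d^{-1/2})Y\big]d^{-a},
\]
and the terms giving $d^{-1/2}$ decay exponentially with depth. Along backward characteristics, $d'\gtrsim\min(1,d+t-t')$.

Put $\mathsf y=\sup_{t'\le t}\ts'^2Y(t')$. The last estimate gives $\ts^2Y_2\le C\s^{1-2\eta}+O(T^{-1})\mathsf y$. Since $1.2<2$, the two integral inequalities then give
\[
\mathsf y\le C\s^{1-2\eta}+O(T^{-1})\,\mathsf y+O(1)\int_0^t\mathsf B\mathsf y\,dt' .
\]
Gronwall's lemma yields $\mathsf y\le C\s^{1-2\eta}$, which closes the argument.

Finally, for $s\ge s_1$ the source of $\psi_2$ is at most $C\s^{1-2\eta}s_1^{-3}d^{-a}$. Integrating it along the characteristic gives $|\psi_2|\le\s^\beta$.
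\end{proof}

Integration in time gives
\begin{equation}\label{shift}
|\TT(t)-t|+|\chi(t)|\le C\s^{1-2\eta}s_1^{-1}=o(\s^{2/3}).
\end{equation}

\subsubsection{The inner region}
Let $\nu=\s/(2\ell_*^3G_*)$ and $\Lambda_\s=\s^{-2/3}\Lambda$, so that $\Lambda_\s^3=\delta^2/(2\nu^2)$. By Airy's equation,
\[
U^A=\delta^2\tau+2\nu\Lambda_\s\,\A\big(\Lambda_\s(iw+\tfrac12\delta^2\tau^2)\big)\qquad\text{solves}\qquad U^A_t-iU^AU^A_w=\nu U^A_{ww}.
\]
Fix $\hh$ with $G_*\tt_1<\hh<G_*\tt_*$. From now on $t$ is the actual time, $\tau=T-t\ge-\tt_1\s^{2/3}$, $s=\max(\tau,0)/T$ and $a=\frac12+\eta$. We work in the half-plane
\[
\Im w\le y_2:=\tfrac q4s^2+\hh\s^{2/3}.
\]
We redefine $h$ as the distance to its boundary, capped at $1$, and we set
\[
w'=w-i\hh\s^{2/3},\qquad d=\min(1,|w'|+s^2+\s^{2/3+\eta}).
\]
By the choice of $\hh$, the poles of $U^A$ are at distance at least $\s^{2/3}/C$ from this half-plane. Put $u^A=U^A_w$. Since $\A(z)=-\sqrt z+O(1/z)$, for $|w|\le1$ we have
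\begin{equation}\label{airy}
|u^A|\le Cd^{-1/2},\qquad |U^A(w)-U^I(w')|\le C\s^{1/3},\qquad |U^A-U^I|\le C\s/d\quad\text{if }d\ge C\s^{2/3}.
\end{equation}
Also $|u^A|\le1.1/\tau$ for $\tau\ge C\s^{1/3}$.

Define $t_2$ by $\frac q4s^2=2s_1^2$. At that time the new half-plane is contained in the one used for the outer region. We start at the time $\TT(t_2)$, and the remaining time is at most $Cs_1$. Now $w=\a-\Gamma(t)$, where $\Gamma=\gamma(t_2)+\chi(t_2)$ initially and
\[
\dot\Gamma=c_1(t,\Gamma+w_2)+iU^A(t,w_2),\qquad w_2=-2is_1^2 .
\]
Set $r=\Im\Gamma+y_2$, and
\[
\phi=U-U(w_2)-U^A+U^A(w_2),\qquad \tilde e=e_1-e_1(w_2),\qquad \tilde c=c_1-\dot\Gamma=-i(U^A+\phi)+\tilde e .
\]

For $t_2\le t\le t_3$, the point $\Gamma+w_2$ lies in the outer region. To see this, let $D=\Gamma(\TT(t))-\chi(t)-\gamma(t)$. By Lemma \ref{lemout}, \eqref{UI} and \eqref{airy},
\[
|\dot D|\le C\big(|D|/s_1+\s^{1-2\eta}s_1^{-2}+s_1^{5/4}\big).
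\]
Hence
\begin{equation}\label{pos}
D=o(\s^{2/3})\qquad\text{on }[t_2,t_3].
\end{equation}

We make the following assumptions, and improve each of them:
\begin{equation}\label{boot}
|u|\le T^{-3/4}d^{-a},\quad |v|\le T^{-5/4}d^{-3/8},\quad |\tilde c+iU^\flat(w')|\le C_0\s^{1/3}+T^{-9/8}\sqrt d,\quad r\ge\s^{2/3+\eta}.
\end{equation}
Here $C_0$ is large compared with the constant in \eqref{airy}. Initially these bounds hold with room to spare, by Lemma \ref{lemout}. In particular, $|u|\ls T^{-1}d^{-1/2}$ and $|v|\ls T^{-2}d^{-3/8}$ at the starting time.

\medskip\noindent\emph{Step 1: Consequences of \eqref{boot}.}
By \eqref{gamma} and \eqref{pos}, $s^2\ls r$. So Lemma \ref{lemrem} applies with $\dd=d$. It gives $|\nabla e_1|\ls T^{-5/4}\rho^{-3/8}$, and therefore
\begin{equation}\label{etilde}
|\tilde e|\ls T^{-5/4}(d+s_1^2)^{5/8}.
\end{equation}
Also $\int\omega_a\,dt\le\s^{1/6-\beta}$. By \eqref{outflow},
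\begin{equation}\label{inflow}
\Im\tilde c-\dot y_2\ge C^{-1}\sqrt d-C\s^{1/3}.
\end{equation}
Thus Lemma \ref{lemhigh} applies, in its second case, with $n=\s^{-2/3-6\eta}$. Its initial energy is controlled by the outer estimate. By \eqref{LK} and Cauchy's estimates,
\begin{equation}\label{S}
\s|\k_\a|+\s|P_-\k_\a|\le\s^{-O(\eta)},\qquad |S_j|\le\s^{-O(\eta)}d^{-1/2}\big[\s(h+\s^{2/3})^{-2}+\s^{1/3}\big].
\end{equation}

From \eqref{sys}, the time derivatives of $G(t,\Re\Gamma)$ and $\ell$ are $O(r^{-a}+\s^{-O(\eta)})$. Hence
\begin{equation}\label{G}
|G(t,\Re\Gamma)-G_*|+|\ell-\ell_*|\le\s^{1/6-\beta},\qquad \Im\dot\Gamma=-G_*+O(\s^{1/7}).
\end{equation}
After $\TT(t_3)$ only a time $Cs_1^2$ remains. So \eqref{gamma}, \eqref{shift}, \eqref{pos} and \eqref{G} give
\begin{equation}\label{pos2}
\Im\Gamma=G_*(T-t)+o(\s^{2/3})\qquad\text{for }t\ge\TT(t_3).
\end{equation}
Since $\hh>G_*\tt_1$, this improves the bound on $r$.

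\medskip\noindent\emph{Step 2: The bound on $v$.}
Along backward characteristics of $c_2-\dot\Gamma\approx2i$, both $h$ and $d$ increase at least linearly in $t-t'$. The terms $v^2$ and $uv$ contribute at most $Cs_1^{1/9}$. Since $r(t')\ge(t-t')/2$, the term $F_2$ contributes at most
\[
d^{-3/8}\int\omega_a(t')(t-t')^{-1/8-\eta}dt'=o(1)d^{-3/8}.
\]
By \eqref{S}, the term $S_2$ contributes at most $\s^{1/3-O(\eta)}d^{-1/2}=o(1)d^{-3/8}$. Thus $|v|\ls T^{-2}d^{-3/8}$.

\medskip\noindent\emph{Step 3: The equation for $\phi$.}
Integrate the first equation in \eqref{uv} from $w_2$ to $w$:
\begin{equation}\label{Ut}
\p_t\big(U-U(w_2)\big)+\big[\tilde cu\big]_{w_2}^w=\int_{w_2}^w\big((iuv+F_1)\,dw+u\,de_1\big)+\s\ell^{-3}\big[P_-(\k_\a+\tfrac12\k^2)\big]_{w_2}^w .
\end{equation}
Subtracting the equation for $U^A$, we get
\begin{equation}\label{phi2}
\phi_t+\tilde c\phi_w-iu^A\phi-\nu\phi_{ww}=(\tilde c\phi_w-\nu\phi_{ww})(w_2)+f,
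\end{equation}
where
\[
f=\int_{w_2}^w\big((iuv+F_1)\,dw+u\,de_1\big)-\tilde eu^A+\Big[\nu v_w+\s\p P_-(\mathsf g\,G\k)+\tfrac12\s\ell^{-3}P_-\k^2\Big]_{w_2}^w
\]
and $\mathsf g=\ell^{-3}G^{-1}-\ell_*^{-3}G_*^{-1}$. Here we used $2P_-(G\k)=u+v$.

Let $R=\s^{-2\beta}s_1^2$, and suppose $|w|\le R\log(1/\s)$. The terms containing $F_1$ and $de_1$ are at most $\omega_aR^{1/2-2\eta}$. By \eqref{boot}, \eqref{etilde} and \eqref{LK}, the terms containing $uv$, $\tilde eu^A$, $v_w$ and $\k^2$ are at most $\s^{1/13}$. By \eqref{G} and the H\"older continuity of $G$, we have $|\mathsf gG\k|\le\s^{-1/6-2\beta}$ on $\Sigma$. So the remaining term is at most $\s^{1/6-3\beta}$, by Lemma \ref{lemrem}(i) and \eqref{LK}. Altogether,
\begin{equation}\label{fint}
\int\sup_{|w|\le R\log(1/\s)}|f|\,dt\le\s^{2/5}.
\end{equation}

\medskip\noindent\emph{Step 4: A maximum principle.}
In this step $|w|$ is the Euclidean norm. Let
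\[
p=|w|^2/R^2,\qquad \Phi(t)=\sup_{\Im w\le y_2}|\phi|e^{-p}.
\]
By Lemma \ref{lemout}, \eqref{UI} and \eqref{airy}, initially
\[
\Phi\le C(\s^{1-2\eta}s_1^{-2}+R^{5/8})\le C\s^{1/3+2\beta-2\eta}.
\]
If $\Phi\ge\s$, the supremum is attained at a point with $|w|\le R\log(1/\s)$. Put $L=\log|\phi|$. Since $\phi$ is holomorphic,
\[
\Re\frac{\tilde c\phi_w}\phi=\Re\tilde c\,L_x+\Im\tilde c\,L_y,\qquad \Re\frac{\phi_{ww}}\phi=L_{xx}+L_x^2-L_y^2 .
\]
At the maximum, $L_x=p_x$ and $L_{xx}\le p_{xx}$. Also $k:=L_y-p_y\ge0$, with $k=0$ unless the point is on the boundary.

Let $\mu(t)$ be the supremum of the negative part of $\Im\tilde c-\dot y_2$. The terms involving $k$ in $\frac d{dt}\log\Phi$ are bounded by $\mu k-\frac\nu2k^2\le\mu^2/(2\nu)$. Thus the viscosity controls the characteristics that enter through the boundary.

Cauchy's estimates at $w_2$, in a disc of radius $s_1^2$, bound the first term on the right of \eqref{phi2} by $C\Phi/s_1$. The terms involving derivatives of $p$ are at most $C/s_1$, by the choice of $R$. Therefore, almost everywhere,
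\[
\dot\Phi\le\Big(\sup|u^A|+\frac{\mu^2}{2\nu}+\frac C{s_1}\Big)\Phi+\sup_{|w|\le R\log(1/\s)}|f| .
\]
By \eqref{inflow}, $\mu\le C\s^{1/3}$, and $\mu=0$ unless $s\le C\s^{1/3}$. So $\int\mu^2/\nu\,dt\le C$. Moreover $\int\sup|u^A|\,dt\le1.1\log(s_1\s^{-1/3})+C$. With \eqref{fint} we obtain
\begin{equation}\label{Phi}
\Phi\le C\s^{-1.1\beta}\big(\s^{1/3+2\beta-2\eta}+\s^{2/5}\big)\le\s^{1/3+\beta/2}.
\end{equation}

\medskip\noindent\emph{Step 5: The bound on $\tilde c$.}
For $|w|\le R$, it is improved by \eqref{Phi}, \eqref{airy}, \eqref{etilde} and Lemma \ref{lemlam}.

For $|w|\ge R$, integrate \eqref{Ut} in time at fixed $w$. This shows that $U-U(w_2)$ differs from its starting value by at most $\s^{-O(\eta)}s_1+\s^{1/7}\sqrt d=o(\sqrt d)$. The functions $U^\flat$ and $U^A(w_2)$ change by at most $Cs_1=o(\sqrt d)$. With \eqref{etilde}, we get $|\tilde c+iU^\flat(w')|\ls T^{-5/4}\sqrt d$.

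\medskip\noindent\emph{Step 6: The bound on $u$.}
Let $R_0=\s^{2/3-\beta/4}$. By \eqref{Phi} and \eqref{LK},
\begin{equation}\label{inner}
|u-u^A|\le\s^{-1/3+\beta/3}\qquad\text{for }|w|\le R/2 .
\end{equation}
So $|u|\le Cd^{-1/2}$ for $d\le R_0$. This improves \eqref{boot} there, because $d^\eta\to0$.

Suppose $d\ge R_0$. Follow the characteristic of $\tilde c$ backwards for a time $\s^{4\eta}\sqrt d$, or until the starting time. Along it, $d$ remains comparable, and by \eqref{inflow} the depth increases at a rate at least $\sqrt d/C$. By \eqref{uv} and \eqref{S}, $u$ changes by at most
\[
C\s^{4\eta}d^{-1/2-2\eta}+\s^{1/7}d^{-a}+\s^{1/3-O(\eta)}d^{-1}=o(1)d^{-1/2}.
\]
If we reach the starting time, then $|u|\ls T^{-1}d^{-1/2}$ at the endpoint. Otherwise $\s^{4\eta}\sqrt d\le Cs_1$, so $d\ll R$, and the endpoint has depth at least $\s^{4\eta}d/C$. There \eqref{Phi} and Cauchy's estimate give $|u-u^A|\le\s^{1/3+\beta/2-O(\eta)}/d=o(1)d^{-1/2}$, while $|u^A|\ls T^{-1}d^{-1/2}$. In both cases,
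\begin{equation}\label{far}
|u|\ls T^{-1}d^{-1/2}\qquad\text{for }d\ge R_0 .
\end{equation}
All the bounds in \eqref{boot} are now improved.

\subsubsection{Conclusion}
The estimates persist up to $T+\tt_1\s^{2/3}$, with $r>0$. This proves the first statement.

Put $\a_\s=\Re\Gamma$. Then $\a_\s(T)\to\a_0(T)$, by \eqref{shift} and \eqref{pos}. On the real axis, $|u|+|v|\le C|\a-\a_\s|^{-1/2}$ in the inner stage, and the analogous bound holds in the outer stage. So $(\theta^\s,G^\s)$ is uniformly bounded in $C^{1/2}$. Up to the time $t_2$, uniform convergence follows from Lemma \ref{lemout} and \eqref{shift}. After $t_2$, both solutions vary by $o(1)$, by \eqref{sys} and \eqref{S}. Interpolation gives the second statement.

Finally, let $t=T+\s^{2/3}\tt$ and $\a=\a_\s(t)+\s^{2/3}\xx$. By \eqref{pos2}, $iw=\s^{2/3}(i\xx-G_*\tt+o(1))$. Therefore
\[
\s^{1/3}u^A=\frac{i\Lambda^2}{\ell_*^3G_*}\A'\big(\Lambda(i\xx-G_*\tt)\big)+o(1).
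\]
In \eqref{curv}, the terms $v$ and $k_0$ are $o(\s^{-1/3})$. For $d\le R_0$, the third statement follows from \eqref{inner} and \eqref{G}. For $d\ge R_0$, both $\s^{1/3}\curv^\s$ and $\mathcal P$ tend to zero, by \eqref{far}. \hfill$\blacksquare$

\appendix
\section{Supporting material for the proofs}

\begin{proof}[Proof of Lemma \ref{lemrem}]
In both cases (W) and (H), the weights have the following properties.
\begin{itemize}
\item $\dd\approx\rho$ for $0\le y\le3r/4$, and $\dd\ls\rho+|y|$ for $y\le0$.
\item For $\a\in\Sigma$, $\dd(\a)\ls\rho\ls\dd(\bar\a)$.
\item Two points of $\Sigma$ at distance $D\le4$ are joined by a path in $\Sigma$ of length $\ls D$, on which $\int\dd^{-a}\ls D^{1-a}$. In case (W), go down, across and up.
\end{itemize}
Write $D=\min(1,|\a-\a'|)$ and $\rho'=\rho(\a')$. Let $\a'$ run over a horizontal line whose distance from $\a$ is at least $r/4$, with $0\le\Im\a'\le3r/4$. Splitting the line according to whether $\rho'\gtrsim\rho$, we find
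\begin{equation}\label{ints}
\int\frac{\rho'^{-a}}D\ls\log(2/\varrho)\,\dd^{-a},\qquad \int\frac{\rho'^{-a}}{D^{1+a}}\ls\varrho^{-a}\dd^{-a}.
\end{equation}
For $\a\in\Sigma$, $\a'$ real and $a\ge1/2$, we also have $\int\rho'^{-a}D^{-a}\ls\rho^{1-2a}\log(2/\rho)$.

(i) For $y\le r/2$, write $P_-F$ as a Cauchy integral over the line $\Im\a'=3r/4$. For $y\ge r/2$, write $P_-F=F-\av F-P_+F$, and compute $P_+F$ on the line $\Im\a'=r/4$. Then use \eqref{ints}.

(ii) The pair $(u,v)$ gives $G_\a$ and $G\k-k_0$, and both are $O(A\dd^{-a})$ on $\Sigma$. Given $\av G$, the condition $\av\k=0$ determines $k_0=O(A^2e^{-r})$. The equation $\av G=\av{e^{i\theta}}\av{e^{-i\theta}}$ is then solved by contraction, with $\av G=1+O(A^2)$. The bounds on $\k,\theta,G,\ell$ follow, and $|\theta(\a)-\theta(\a')|\ls AD^{1-a}$. For large $r$ we use that functions with mean zero decay exponentially into the strip. On the real axis, $|G_\a|+|G\k|\ls Ae^{-r}\rho^{-a}$.

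For $|\a-\a'|\le4$,
\[
z(\a)-z(\a')=(\a-\a')z_\a(\a')\big(1+O(AD^{1-a})\big).
\]
For larger distances we use $z(\a)-z(\a')-(\a-\a')=O(A)$. Hence
\[
|N|\ls AD^{-a},\qquad |\p_\a N|\ls A\big(\dd^{-a}D^{-1}+D^{-1-a}\big).
\]
Formula \eqref{K}, with $\a'$ real, continues $K_2-iK_1$ to $\Sigma$. Replacing $i$ by $-i$ continues $K_2+iK_1$. This gives the bound on $K_j$, and then those on $b$ and $e_j$. For $y\ge r/4$, it also gives
\[
|\p K_j|\ls A^2e^{-r}\varrho^{-a}\log(2/\varrho)\dd^{-a}.
\]

Let $\mathcal C_\pm$ be the kernels of $P_\pm$. Since $P_-u^*=0$,
\[
P_-(c^*u^*)(\a)=\int_0^{2\pi}\mathcal C_-(\a-\a')\big(c^*(\a')-c^*(\a)\big)u^*(\a')\,d\a' .
\]
This kernel obeys the same bounds as $N$. The same is true for $P_-(cv^*)$. Part (i) now gives $|\mathcal F_j|\ls A^2\omega_a\dd^{-a}$.

It remains to estimate $\p P_-(e_1u)-e_1u_\a$. For $y\le r/2$ it equals
\[
\int_{\Im\a'=3r/4}\mathcal C_-'(\a-\a')\big(e_1(\a')-e_1(\a)\big)u(\a')\,d\a' .
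\]
For $y\ge r/2$ it equals $u\,\p e_1$ minus the analogous integral, with $\mathcal C_+$, over the real axis. We have $|\nabla e_1|\ls Ae^{-r}\varrho^{-a}$. So both expressions are $O(A^2\omega_a\dd^{-a})$, by \eqref{ints}. The term with $e_2v$ is treated identically.

(iii) Regard $u,v,u^*,v^*$ as four independent holomorphic functions. All the quantities above depend holomorphically on them and obey the same bounds. Cauchy's estimate on a ball of radius comparable to $A$ gives the claim.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lemlam}]
First let $s'=s$ and $y\le0$. Lagrange's inversion formula gives
\[
\zeta=\sum_{n\ge1}p_ne^{-inw},\qquad p_n=\frac{(n(1-s))^{n-1}e^{-n(1-s)}}{n!},\qquad \sum p_n=1 .
\]
So $|\zeta|\le1$, and $\zeta$ is continuous uniformly in $s$. Put $\varsigma=1-\zeta$ and $\mathsf r=\Re\varsigma\ge0$. Then $j=s+(1-s)\varsigma$ satisfies $|j|\ge s$ and $|j|\approx s+|\varsigma|$. For small $\varsigma$, the defining equation reads
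\begin{equation}\label{quad}
iw=s\varsigma+\tfrac12\varsigma^2+O(|\varsigma|^3).
\end{equation}
Hence $s+|\varsigma|\approx\sqrt d$. The inequality $|\zeta|^2\le e^{-2(1-s)\mathsf r}$ gives $|\varsigma|^2\le2s\mathsf r+2\mathsf r^2$. Therefore
\begin{equation}\label{re}
s+\mathsf r\gtrsim\sqrt d ,
\end{equation}
with an absolute constant.

Now continue $\zeta$ vertically from the real axis to the rest of $\Omega_s$, and then from $s$ to $s'$. Along the way $|\zeta_w|\ls d^{-1/2}$ and $|\zeta_s|\ls1$. So $\zeta$ and $j$ change by $O(q\sqrt d)$, with absolute constants. For small $q$, the function $j$ changes by a relative amount $O(q)$. Thus the continuation is possible and the stated bounds hold. The expansion follows from \eqref{quad}.

Finally, let $0<y\le q's^2+q^2|\sin\frac x2|$. Then
\[
|\zeta(s,w)-\zeta(s,x)|\le(1+O(q))q's+O(q^2\sqrt d).
\]
So the left side of \eqref{outflow} is at least $\frac12q's+\mathsf r-O(q^2\sqrt d)$, where $\mathsf r$ is evaluated at $x$. For $y\le0$ the same bound holds with $\mathsf r$ evaluated at $w$. By \eqref{re}, this is $\gtrsim q\sqrt d$.
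\end{proof}

\end{document}
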